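\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\tB}{\widetilde{\mathcal B}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tM}{\widetilde M}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\SRat}{SRat}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Stably rational intersections of three quadrics]{Stably rational irrational complete intersections of three quadrics in $\p^7$}
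\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are smooth complex complete intersections of three quadrics in $\p^7$ which are stably rational but not rational. They contain no surface of odd degree. They come in infinitely many families, each with nine birational moduli, which are dense in an explicit ten dimensional locus of the moduli space.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cM$ be the moduli space of smooth complex complete intersections of three quadrics $X\subset\p^7$, and let $\Rat(\cM)\subseteq\SRat(\cM)$ be the loci of rational and of stably rational fourfolds. Both are countable unions of closed subsets by \cite{KT,NS}. Hassett, Pirutka and Tschinkel \cite{HPT} proved that a very general $X$ lies outside $\SRat(\cM)$, while $\Rat(\cM)$ is dense. Russo and Staglian\`o \cite[Theorem 1.7]{RS} put the rationality construction in an intrinsic form: $X$ is rational as soon as it contains a surface of odd degree. They raised the problem of describing the two loci, and asked whether their condition is necessary for rationality. To our knowledge, all the stably rational $X$ known so far contain a surface of odd degree.

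We give a second construction, which needs no such surface, and deduce that
$$\Rat(\cM)\subsetneq\SRat(\cM).$$
Let $Q_0,Q_1,Q_2$ be quadratic forms in six variables such that $\det(wQ_0+t_0Q_1+t_1Q_2)$ is a polynomial in $t_0$, $t_1$ and $w^3-3t_0t_1w$. The fourfolds
$$X=\{x_0x_1=Q_0,\ x_0^2=Q_1,\ x_1^2=Q_2\}\subset\p^7$$
have ten moduli. Under explicit transversality conditions, we show that $X\times\p^{11}$ is rational whenever the K3 surface $\{Q_0=Q_1=Q_2=0\}\subset\p^5$ contains a \emph{curve} of odd degree (Theorem \ref{stable}). This happens along a dense set of nine dimensional families whose very general member is not rational. Each family has nine birational moduli and contains irrational members defined over a number field. These statements form our main result, Theorem \ref{main}.

Stable rationality comes from a fibration of $X$ in cubic surfaces, to which we apply the theorem of Tschinkel and Zhang \cite{TZ} on quartic del Pezzo surfaces. That theorem extends the method of \cite{BCSS}. The Chebyshev polynomial $w^3-3tw$ already occurs in the stably rational cubic hypersurfaces of \cite{TZ}, from which stably rational irrational Fano fourfolds of Picard number two were obtained in \cite{GX}. In our case the fibration is not visible in the equations of $X$. We find it by descending a quadratic form along a cubic field extension.

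For irrationality we need the converse of the theorem of Russo and Staglian\`o, which we prove in Theorem \ref{converse}. The proof follows the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, and rests on Iritani's blow-up formula \cite{I3}. Integral refinements for transcendental lattices of fourfolds were given in \cite{OAI,Gu}. We also need the algebraic part of the lattice, with its Euler form. For this we establish, in dimension at most four, a form of the compatibility with Orlov's decomposition which is predicted in \cite[\S 1.1]{I3} and proved for toric blow-ups in \cite{I5}. Along the extremal ray this compatibility is essentially due to Shen and Shoemaker \cite{ShSh}.

We do not obtain a complete description of $\SRat(\cM)$. In particular, we do not know whether $\SRat(\cM)\setminus\Rat(\cM)$ is dense in $\cM$, and we make no claim that the factor $\p^{11}$ is optimal.

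\section{Preliminaries}

\subsection{Quadratic forms}\label{forms}
All fields contain $\C$. We refer to \cite{Lam,GS} for residues of quadratic forms and of Brauer classes, and for the following facts. An anisotropic form stays anisotropic over an extension of odd degree (Springer's theorem). The quaternion symbol $(d,f)$ vanishes over $F$ if and only if $f$ is a norm from $F(\sqrt d)$, and then $f\langle1,-d\rangle\simeq\langle1,-d\rangle$. A form of dimension four is isotropic if and only if it is so over its discriminant extension. Hence
\begin{equation}\label{iso}
\langle1,-d_1\rangle\perp-c\langle1,-d_2\rangle\text{ is isotropic over }F\iff(d_2,c)=0\text{ over }F(\sqrt{d_1d_2}).
\end{equation}

\subsection{The quadric surface attached to $X\subset\p^7$}\label{attached}
Let $K$ be the function field of the net of quadrics through $X$. Since $X$ contains a line, the generic member of the net is the sum of two hyperbolic planes and of a form $q_X$ of dimension four over $K$. This form is unique by Witt cancellation. The quadric $q_X=0$ is the generic fiber of Beauville's quadric bundle, so its function field is $\C(X)$, see \cite[\S 1.6]{RS}.

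The proof of \cite[Theorem 1.7]{RS} shows that $q_X$ is isotropic if $X$ contains a surface of odd degree. We also recall from \cite[\S 1.5]{RS} that the Hodge classes in $H^4(X,\Z)$ are algebraic, by a theorem of Colliot-Th\'el\`ene and Voisin. For very general $X$ they are multiples of $h^2$, where $h$ is the hyperplane class.

\subsection{Stably rational cubic surfaces}
Let $V$ be a smooth cubic surface over a field $k$, containing a $k$-line. Contracting the line gives a quartic del Pezzo surface with a $k$-point. Projecting from it gives a conic bundle with five singular fibers. The Galois group acts on their ten components by signed permutations of $\{1,\dots,5\}$ with an even number of sign changes.

Let $I_3$ be the subgroup, of order $24$, of those which preserve $\{1,2,3\}$ and change all three or none of these signs, according as the induced permutation of $\{1,2,3\}$ is odd or even. Up to renumbering, this is the group $I_3$ of \cite[Proposition 4.1]{TZ}. It is normalized by the sign change at $4$, so the parity of the labelling of the components is irrelevant.

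\begin{thm}[{\cite[Corollary 4.3 and the end of \S 4]{TZ}}]\label{TZ}
If the Galois group acts through $I_3$, then $V\times\p^{11}$ is rational over $k$.
\end{thm}

\section{Fibrations in cubic surfaces on some $X\subset\p^7$}

\subsection{A ten dimensional family}
Let $(w:t_0:t_1)$ be coordinates on $\p^2$ and put $T=w^3-3t_0t_1w$. The map $(t_0,t_1,T):\p^2\to\p(1,1,3)$ is finite of degree three, and
\begin{equation}\label{cheb}
d_1:=T^2-4t_0^3t_1^3=(w^2-4t_0t_1)(w^2-t_0t_1)^2.
\end{equation}
The curve $d_1=0$ in $\p(1,1,3)$ has two cusps. For a pair $b=(B,C)$ of binary forms in $t_0,t_1$ of degrees $3$ and $6$, put
$$d_2=(T+B)^2-C.$$
The equation $d_2=0$ defines a curve $G\subset\p(1,1,3)$ and a plane sextic $\Delta$, which is a triple cover of $G$. Let $\cB\subset\C^{11}$ be the open set on which:
\begin{itemize}
\item $t_0C$ is squarefree, so that $G$ is smooth of genus two;
\item $G$ avoids the cusps of $d_1=0$ and is transversal to this curve;
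\item $\Delta$ is smooth and transversal to the conic $w^2=4t_0t_1$.
\end{itemize}
It is not empty by Bertini's theorem.

Every smooth sextic is the discriminant of a net $Q=wQ_0+t_0Q_1+t_1Q_2$ of quadratic forms in six variables $y$. Up to congruence, these nets correspond to the theta characteristics without sections \cite[Proposition 4.2, Remark 4.4]{Be}. So the pairs formed by a point of $\cB$ and such a theta characteristic on $\Delta$ form a variety $\tB$, \'etale over $\cB$. For $b\in\tB$ we set
$$\Sigma_b=\{Q_0=Q_1=Q_2=0\}\subset\p^5,\qquad X_b=\{x_0x_1=Q_0,\ x_0^2=Q_1,\ x_1^2=Q_2\}\subset\p^7.$$

\begin{lem}\label{moduli}
The varieties $\Sigma_b$ and $X_b$ are smooth complete intersections. The fibers of the maps $b\mapsto[\Sigma_b\subset\p^5]$ and $b\mapsto[X_b]$ have dimension one.
\end{lem}

\begin{proof}
Let $p$ be a smooth point of the discriminant of a net, and let $v\ne0$ lie in the kernel of the corresponding form. Evaluating the net at $v$ gives a nonzero linear form on $\p^2$, which defines the tangent line at $p$. This shows that $\Sigma_b$ is smooth. A singular point $(x,y)$ of $X_b$ would lie in the kernel of a member of the net $(t_0x_0^2+wx_0x_1+t_1x_1^2)-Q$, and the linear forms attached to $x$ and to $y$ would be equal. Then both $x$ and $y$ would be nonzero, and the conic would be tangent to $\Delta$.

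Each of $\Sigma_b$ and $X_b$ determines the plane curve $\Delta$. By de Franchis' theorem, $\Delta$ has finitely many maps onto curves of genus two. The fibers of $\Delta\to G$ are collinear triples, and they determine the pencil $\langle t_0,t_1\rangle$. The linear form $w$ is determined up to a scalar by having trace zero. Then $-3t_0t_1$ is the second symmetric function of its conjugates. So $\Delta$ determines $b$ up to finitely many choices and up to the action $(t_0,t_1)\mapsto(\lambda t_0,\lambda^{-1}t_1)$.
\end{proof}

\subsection{Descent along the triple cover}
From now on put $t_0=1$ and $t_1=t$, so that $C$ is a polynomial of degree six. Let $K=\C(t,w)\supset K_0=\C(t,T)$. For a polynomial $c(t)$ put
$$q_{b,c}=\langle1,-d_1\rangle\perp-c\langle1,-d_2\rangle.$$

\begin{prop}\label{descent}
If $\Sigma_b$ contains a curve of odd degree, then $q_{X_b}$ is similar over $K$ to $q_{b,c}$, for some divisor $c$ of $C$ of odd degree.
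\end{prop}

\begin{proof}
Take a point $v\in\Sigma_b$ outside the curve. Over $K$, the curve meets the tangent hyperplane $v^\perp$ of $Q$ in a closed point of odd degree. By Springer's theorem the form on $v^\perp/v$ is isotropic. So $Q$ is Witt equivalent to $f\langle1,-d_2\rangle$ for some $f\in K^*$. By \eqref{cheb} we have $x_0^2+wx_0x_1+tx_1^2\simeq\langle1,-d_1\rangle$, and therefore
$$q_{X_b}\simeq\langle1,-d_1\rangle\perp-f\langle1,-d_2\rangle.$$
The Galois closure of $K/K_0$ is $K(\sqrt{d_1})$. Let $f',f''$ be the conjugates of $f$, and let $f_0=ff'f''\in K_0$. Then $f'f''$ is a norm from $K(\sqrt{d_1})$ to $K$. Multiplying by it, we see that $q_{X_b}$ is similar to $\langle1,-d_1\rangle\perp-f_0\langle1,-d_2\rangle$. It remains to find $c$ with $(d_2,f_0)=(d_2,c)$ over $K_0$.

Compare the second residues of $Q$ and of $f\langle1,-d_2\rangle$. This shows that $(d_2,f)$ is unramified on the affine plane away from $\Delta$. It also shows that its residue along $\Delta$ is a principal $5\times5$ minor $m$ of $Q$ not vanishing identically on $\Delta$. The adjugate of $Q$ is symmetric of rank one along $\Delta$, so the quintic $m$ cuts an even divisor on $\Delta$. Its norm is a section of $\mathcal O_G(15)$ with even divisor. Hence the dehomogenized norm $g\in\C(G)$ has even valuation at the finite points of $G$, and odd valuation at the two points over $t=\infty$.

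View $K_0$ as the function field of the $T$-line over $k_0=\C(t)$, and $G$ as a closed point of degree two of this line. The class $(d_2,f_0)$ is the corestriction of $(d_2,f)$. So it has residue $g$ at $G$ and no other residue at finite distance. It has no residue at $T=\infty$, where $d_2$ is a local square. By Faddeev's reciprocity law, the norm of $g$ to $k_0$ is a square. By Hilbert's Theorem 90, $g$ is then equal, up to squares, to a squarefree polynomial $c(t)$. The valuations of $g$ show that $c$ divides $C$ and has odd degree. Finally, $(d_2,f_0)$ and $(d_2,c)$ have the same residues, and they are equal because $\operatorname{Br}(k_0)=0$.
\end{proof}

\begin{thm}\label{stable}
Let $b\in\tB$. If $\Sigma_b$ contains a curve of odd degree, then $X_b\times\p^{11}$ is rational.
\end{thm}

\begin{proof}
We have $(s+T+B)^2-d_2=s^2+2(T+B)s+C$. So by \S\ref{attached} and Proposition \ref{descent}, $X_b$ is birational to the hypersurface
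$$x^2+wxy+ty^2=c(t)\bigl(s^2+2(w^3-3tw+B(t))s+C(t)\bigr)$$
in $\mathbb A^5$. Over $k=\C(s,t)$ this is an affine part of the cubic surface
$$V:\quad z(x^2+ty^2)+wxy=2cs\,(w^3-3twz^2-\beta z^3),\qquad\beta=-B-\frac{s^2+C}{2s}.$$
It contains the line $w=z=0$. The residual conic bundle has discriminant $(w^2-4tz^2)(w^3-3twz^2-\beta z^3)$. This has five distinct roots, because $\beta^2\ne4t^3$. Moreover $x^2+ty^2$ and $xy$ have no common zero on the line. Hence $V$ is smooth.

Let $w_1,w_2,w_3$ be the roots of $w^3-3tw-\beta$. The components of the fiber over $w_i$ correspond to the square roots of
$$w_i^2-4t=-\tfrac13(w_j-w_l)^2,\qquad\{i,j,l\}=\{1,2,3\}.$$
So these six components are permuted like the ordered pairs $(j,l)$. Give the sign $+$ to the cyclically ordered pairs. A Galois element then changes all three signs if it permutes the $w_i$ oddly, and none of them otherwise. Theorem \ref{TZ} applies, and $k$ is purely transcendental over $\C$.
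\end{proof}

\subsection{Curves of odd degree without surfaces of odd degree}
We must impose a curve of odd degree on $\Sigma_b$ while keeping $q_{b,c}$ anisotropic. The second condition is controlled by another surface.

Let $J_b$ be the minimal resolution of the double cover of the Hirzebruch surface $\mathbb F_3\to\p(1,1,3)$ branched along $d_1d_2=0$. The branch curve has $12$ nodes and $2$ cusps, and it is disjoint from the negative section. The $J_b$ form a smooth family over $\cB$. The canonical class is the pull-back of a ruling. Hence $p_g=2$, $q=0$, $h^{1,1}=30$, and the holomorphic $2$-forms are
$$\omega_\ell=\ell(t)\,\frac{dt\wedge dT}{\sqrt{d_1d_2}},\qquad\deg\ell\le1.$$
Let $\rho_0$ be the Picard number of a very general $J_b$.

\begin{lem}\label{picard}
There is a dense Zariski open set $\cB^\circ\subset\cB$ with the following property. If $b\in\cB^\circ$ and $\rho(J_b)=\rho_0$, then $q_{b,c}$ is anisotropic over $K$ for every divisor $c$ of $C$ of odd degree.
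\end{lem}

\begin{proof}
By Springer's theorem we may work over $K_0$. We first treat very general $b$. In the affine space of triples $(B,c,C/c)$ of given degrees, the existence of a nonzero polynomial zero of $q_{b,c}$ of bounded degree is a closed condition. So one anisotropic example for each value of $\deg c$ is enough, even outside $\cB$. Put $\varpi=t-1$ and take
$$B=-2-3\varpi,\qquad C=\varpi^4t^2,\qquad c=\varpi,\ \varpi^3\text{ or }\varpi^3t^2.$$
With $u=(T+B)/\varpi^2$ we have $K_0=\C(u)(\varpi)$ and
$$d_1=\varpi^2(4u-3+O(\varpi)),\qquad d_2=\varpi^4(u^2-1+O(\varpi)).$$
The two residue forms of $q_{b,c}$ at $\varpi$ are $\langle1,3-4u\rangle$ and $\langle1,1-u^2\rangle$. Both are anisotropic over $\C(u)$, so $q_{b,c}$ is anisotropic.

Let $J_b^\circ\subset J_b$ be the complement of the zeros and poles of $d_2$ and $C$. Choose $\cB^\circ$, defined over $\overline{\mathbb Q}$, over which the pairs $(J_b,J_b^\circ)$ form a topologically locally trivial family. Continue $c$ locally by following the roots of $C$. The cup product of the Kummer classes of $d_2$ and $c$ is then a locally constant class in $H^2(J_b^\circ,\Z/2)$. By \eqref{iso} and the Kummer sequence, $q_{b,c}$ is isotropic if and only if this class comes from $\operatorname{NS}(J_b)$. If $\rho(J_b)=\rho_0$, every class in $\operatorname{NS}(J_b)$ stays algebraic near $b$. Isotropy at $b$ would then give isotropy at very general points near $b$.
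\end{proof}

The surface $J_b$ carries $19$ independent algebraic classes. Two come from $\mathbb F_3$, sixteen are exceptional curves, and one is the difference of the two curves over the negative section. Let $W_b\subset H^{1,1}(J_b)$ be their orthogonal complement, of dimension $11$. With $\nabla$ the Gauss--Manin connection, consider the closed cone
$$R_b=\{\nu\in W_b:\text{ for some }\ell\ne0,\ (\nu,\nabla_\xi\omega_\ell)=0\text{ for all }\xi\in T_b\cB\}.$$

\begin{lem}\label{cone}
We have $\dim R_b\le9$ outside a proper closed analytic subset of $\cB$.
\end{lem}

\begin{proof}
Use the ordered roots of $C$ as parameters, together with its leading coefficient and $B$. Specialize to $C=\prod_{i=1}^3(t-a_i)^2$, with $B$ and the $a_i$ general. The branch curve acquires three more nodes, and in these parameters the family has a simultaneous resolution. By semicontinuity it suffices to prove the bound at this point.

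Let $\epsilon_i$ be the difference of the two roots near $a_i$, and let $\delta_i$ be the class of the new exceptional curve over $a_i$. By the local model of a node, the period $(\delta_i,\omega_\ell)$ has differential $\kappa_i\ell(a_i)\,d\epsilon_i$ with $\kappa_i\ne0$. So the map $\xi\mapsto\nabla_\xi\omega_\ell$ to $W_b$ has rank at least $3$, except for three points $[\ell]\in\p^1$ where it has rank at least $2$. Thus $R_b$ is swept out by a one parameter family of subspaces of dimension at most $8$ and by three subspaces of dimension at most $9$.
\end{proof}

The next proof refines the usual density argument for Noether--Lefschetz loci, see \cite[\S 5.3.4]{Vo}.

\begin{prop}\label{dense}
Every nonempty analytic open subset of $\tB$ meets an irreducible algebraic hypersurface $\cD\subset\tB$ such that:
\begin{enumerate}
\item $\Sigma_b$ contains a curve of odd degree for every $b\in\cD$;
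\item a very general $b\in\cD$ lies over $\cB^\circ$ and has $\rho(J_b)=\rho_0$;
\item the image of $\cD$ in $\cM$ has dimension nine.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{moduli} and the local Torelli theorem, the period map of the K3 surfaces $\Sigma_b$ has generic rank $10$. In the given open set choose $b_0$ over $\cB^\circ$ at which the rank is $10$ and $\dim R_{b_0}\le9$. Trivialize the cohomology over a small ball $O$ around $b_0$. For $\lambda\in H^2(\Sigma_{b_0},\C)$ and $\nu\in H^2(J_{b_0},\C)$, let $N(\lambda),N(\nu)\subset O$ be the loci where these classes are orthogonal to $H^{2,0}$. For $\lambda$ of type $(1,1)$ at $b_0$, let $d_\lambda\in T^*_{b_0}O$ be the differential of the period defining $N(\lambda)$. The $d_\lambda$ with $\lambda$ real are Zariski dense in a subspace of dimension $10$.

Let $\nu\in R_{b_0}$ with $N(\nu)\neq O$. Suppose that a smooth hypersurface germ through $b_0$ lies in $N(\nu)$. Then the equation of its tangent hyperplane divides the initial form of the first nonzero function among $(\nu,\omega_1)$ and $(\nu,\omega_t)$. The order of this form takes finitely many values on the finite dimensional space $W_{b_0}$. So there is a finite stratification of $\p(R_{b_0})$ on whose strata the form depends algebraically on $\nu$. Hence all these tangent hyperplanes lie in a subvariety of $\p(T^*_{b_0}O)$ of dimension at most $8$. Choose a real class $\lambda_0$ of type $(1,1)$ at $b_0$ with $d_{\lambda_0}\ne0$ outside this subvariety. Shrink $O$ to a polydisc in which $N(\lambda)$ is a graph, depending continuously on $\lambda$, for $\lambda$ near $\lambda_0$.

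Let $E_0\subset H^2(J_{b_0},\R)$ be the space of classes with $N(\nu)=O$, and let $E$ be a complement. We claim that $N(\lambda_0)\not\subset N(\nu)$ for $0\ne\nu\in E$. Otherwise $\nu$ has type $(1,1)$ at $b_0$. Subtracting a combination of the $19$ classes does not change $N(\nu)$, so we may assume $\nu\in W_{b_0}$. The differentials of $(\nu,\omega_1)$ and $(\nu,\omega_t)$ are both multiples of $d_{\lambda_0}$. Thus $\nu\in R_{b_0}$, against the choice of $\lambda_0$. By compactness of the unit sphere of $E$, the claim remains true for all $\lambda$ near $\lambda_0$.

The hyperplane class of $\Sigma_{b_0}$ is primitive by the Lefschetz theorem. So the real multiples of integral classes of odd degree are dense, and we take $\lambda$ of this form. Then $N(\lambda)$ is a branch of an algebraic Noether--Lefschetz hypersurface $\cD$, which satisfies (1). At a very general point of $N(\lambda)$ every integral $(1,1)$-class of $J_b$ lies in $E_0$, which gives (2). Finally, the periods are locally constant along the orbits found in Lemma \ref{moduli}. So $\cD$ is a union of such orbits, which gives (3).
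\end{proof}

\section{The quantum connection and blow-ups}

The notation of this section is independent of the previous one.

\subsection{The growth filtration}\label{growth}
Let $Y$ be a connected smooth projective variety and $H(Y)=H^{\rm even}(Y,\C)$. Let $\Lambda(Y)$ be $K^0_{\rm top}(Y)$ modulo torsion. It carries the unimodular Euler form $\chi$, and a Hodge structure of weight zero induced by $\ch$ from $\bigoplus H^{2p}(Y,\mathbb Q)(p)$.

Fix an ample class $\omega$ and a homogeneous basis $\phi_i$ of $H(Y)$. Curve classes are taken modulo torsion. We call $Y$ \emph{convergent} if its genus zero Gromov--Witten invariants satisfy
\begin{equation}\label{bound}
|\langle\phi_{i_1},\dots,\phi_{i_m}\rangle_d|\le m!\,C^{m+\omega\cdot d}
\end{equation}
for some constant $C$. By the divisor and dimension axioms, the part of the potential with $\omega\cdot d=l>0$ is a polynomial of degree $O(l)$ in the exponentials $e^{\pm\tau^i}$ of integral coordinates on $H^2$ and in the other coordinates. A bound $C^l$ for such polynomials on one ball gives a bound of the same kind for their coefficients. So \eqref{bound} is equivalent to the convergence of the quantum product, with Novikov variables $Q^d=x^{\omega\cdot d}$, near any one point $(x,\tau)=(0,\tau_0)$.

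Suppose $Y$ convergent and put $Q=1$. Let $\Omega_Y\subset H(Y)$ be the open set where the sum over $d$ converges absolutely and locally uniformly. It is stable under translation by $-\R_{\ge0}\omega$, and these translations move any compact set into it. Hence it is connected. On $\Omega_Y\times\C^*$ we have the quantum connection
$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star_\tau,\qquad\nabla_{z\partial_z}=z\partial_z-z^{-1}E\star_\tau+\mu,$$
where $E$ is the Euler field and $\mu$ is the grading operator.

Let $M_Y(\tau,z)=1+O(z^{-1})$ be the fundamental solution given by descendant invariants. It satisfies $z\partial_\alpha M_Y=M_Y\circ(\alpha\star_\tau)$, and its inverse is the adjoint of $M_Y(\tau,-z)$. Put $\Ch=\sum(2\pi i)^p\ch_p$, and let $\hG_Y$ be the product of the $\Gamma(1+\delta)$ over the Chern roots $\delta$ of $T_Y$. By \cite{I2,GGI}, the flat sections are
$$s_Y(a)=M_Y^{-1}z^{-\mu}z^{c_1(Y)}\hG_Y\Ch(a),\qquad a\in\Lambda(Y)_\C,$$
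and they satisfy
\begin{equation}\label{pairing}
\bigl(s_Y(a)(e^{-\pi i}z),s_Y(a')(z)\bigr)=(2\pi)^{\dim Y}\chi(a,a').
\end{equation}

For $a\ne0$ and $\theta\in\R$ put
$$h_a(\tau,\theta)=\lim_{\varrho\to0^+}\varrho\log\|s_Y(a)(\tau,\varrho e^{i\theta})\|.$$
By Perron's theorem \cite[Ch.~X, \S 11]{Ha}, this limit exists and equals $\ell_u(\theta)=-\operatorname{Re}(ue^{-i\theta})$ for an eigenvalue $u$ of $E\star_\tau$. Moreover, the dimension of $\{a:h_a\le c\}$ is the number of eigenvalues with $\ell_u(\theta)\le c$, counted with multiplicity. These subspaces form the \emph{growth filtration} of $\Lambda(Y)_\C$ at $(\tau,\theta)$.

The derivatives of a flat section $s$ in $\tau$ and $\theta$ are $O(\|s\|/|z|)$, so $h_a$ is continuous. By the Phragm\'en--Lindel\"of principle, $h_a+\partial_\theta^2h_a$ is a nonnegative measure. We call $(\tau,\theta)$ \emph{generic} if $E\star_\tau$ has the largest possible number of distinct eigenvalues and the corresponding $\ell_u(\theta)$ are distinct. By continuity, the filtration is constant near a generic point.

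A filtration of $\Lambda(Y)_\C$ is \emph{admissible} if each step is spanned by a sublattice of $\Lambda(Y)$ on which $\chi$ is unimodular. Consecutive sublattices $F'\subset F$ then satisfy $F=F'\oplus A$, where $A=\{a\in F:\chi(F',a)=0\}$. We call the $(A,\chi)$ the \emph{factors} of the filtration. We shall use the following remark.

\smallskip
$(*)$ \emph{Let $\Lambda(Y)=\bigoplus\Lambda_i$ with $\chi(\Lambda_i,\Lambda_j)=0$ for $i<j$. Adding the $\Lambda_i$ one at a time, in any order, gives an admissible filtration. Its factors project isometrically onto the $\Lambda_i$.}
\smallskip

Indeed, $\chi$ is block triangular on every partial sum. To make $a\in\Lambda_i$ right orthogonal to the blocks already added, one corrects it only by elements of $\Lambda_j$ with $j>i$. This does not change $\chi(\Lambda_i,a)$.

We call $Y$ \emph{good} if it is convergent and its growth filtration is admissible at some generic point. The next lemma is a version of the mutation argument of \cite{GGI,SaSh}.

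\begin{lem}\label{mutation}
If $Y$ is good, the growth filtration at every generic point is admissible and consists of Hodge substructures. Up to order and Hodge isometry, its factors do not depend on the point.
\end{lem}

\begin{proof}
Let $\zeta\in S^1$ act on $H^{p,q}$ by $\zeta^{p-q}$. Virtual classes are algebraic, so this action preserves the quantum connection, and the spectrum is constant along the orbit of $\tau$. Since the filtration is locally constant at generic points, it is invariant under $S^1$.

Let $(\tau,\theta)$ be generic. Let $V_u$ be the space of those $a$ with $h_a\le\ell_u$ at both $\theta$ and $\theta+\pi$. By a dimension count, $\dim V_u$ is at least the multiplicity of $u$. For $0\neq a\in V_u$ and $g=h_a-\ell_u$ we have
$$0\le\int_\theta^{\theta+\pi}\sin(\psi-\theta)\,(g+g'')\,d\psi=g(\theta)+g(\theta+\pi)\le0.$$
So $g+g''=0$ on the interval and $g(\theta)=0$. By genericity $g$ vanishes near $\theta$, hence on all of $[\theta,\theta+\pi]$. Thus $\Lambda(Y)_\C=\bigoplus V_u$, and this sum splits the filtration in every generic direction of the interval. By \eqref{pairing}, $\chi(V_u,V_v)=0$ if $\ell_u(\theta)<\ell_v(\theta)$.

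The $V_u$ are therefore the successive right orthogonals in the filtration at $\theta$, and the successive left orthogonals in the filtration at $\theta+\pi$. If either filtration is admissible, then $\Lambda(Y)=\bigoplus(V_u\cap\Lambda(Y))$, and $(*)$ applies in every generic direction of the interval. So admissibility and the factors do not depend on $\theta$. They are locally constant in $\tau$, and $\tau$ varies in the complement of a proper analytic subset of $\Omega_Y$, which is connected.
\end{proof}

For $Y$ good we call the factors the \emph{atoms} of $Y$. We write $\At(Y)$ for their sum in the free abelian group on Hodge isometry classes.

\subsection{Iritani's decomposition along the extremal ray}
Let $\dim Y\le4$, and let $\varphi:\tY\to Y$ be the blow-up of a connected smooth $\iota:Z\hookrightarrow Y$ of codimension $r=k+1\ge2$. Let $\jmath:D\hookrightarrow\tY$ be the exceptional divisor and $\pi:D\to Z$ the projection. Let $\delta_1,\dots,\delta_r$ be the Chern roots of $N_{Z/Y}$, and let $\rho=\sum\delta_i$. Orlov's theorem \cite{Or} gives a semiorthogonal decomposition
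\begin{equation}\label{orlov}
\Lambda(\tY)=\varphi^*\Lambda(Y)\oplus\bigoplus_{j=0}^{k-1}\Phi_j\Lambda(Z),\qquad\Phi_j(a)=\jmath_*(\pi^*a)\otimes\mathcal O(-jD),
\end{equation}
in which the embeddings preserve $\chi$ and the Hodge structures.

Let $Q$ be the Novikov variable of $Y$, and let $q$ be a further variable. Take $Q^{\varphi_*d}q^{-D\cdot d}$ and $Q^{\iota_*d}q^{-\rho\cdot d/k}$ as the Novikov monomials of $\tY$ and $Z$. Put $y_j=e^{-(2j+1)\pi i}q$. A superscript $\circ$ denotes the value at $Q=\tilde\tau=0$.

\begin{thm}[{\cite[Theorem 5.18, \S 5.8]{I3}, \cite[\S\S 2, 3]{I4}}]\label{iritani}
There are a formal invertible change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{k-1})$ and an isomorphism
$$\Psi=(\Psi_Y,\Psi_{Z,0},\dots,\Psi_{Z,k-1}):H(\tY)\to H(Y)\oplus H(Z)^{\oplus k}$$
which intertwines the quantum connections, including the $z$ and Novikov directions, and the pairings $\int f(-z)g(z)$. Both are homogeneous. They are power series in $Q,\tilde\tau$ (and $z$, for $\Psi$) whose coefficients are Laurent polynomials in a root of $q$. For $\alpha\in H(Y)$ and $\beta\in H(Z)$, and with constants $\kappa_j\ne0$,
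\begin{align*}
\tau^\circ&=O(q^{-1}),&\varsigma_j^\circ&=ky_j^{1/k}+(2j+1)\pi i\rho/k+O(q^{-1/k}),\\
\Psi_Y^\circ(\varphi^*\alpha)&=\alpha+O(q^{-1}),&\Psi_{Z,j}^\circ(\jmath_*\pi^*\beta)&=\kappa_j\,q^{(2-r)/2k}\bigl(\beta+O(q^{-1/k})\bigr).
\end{align*}
Let $\tM$ and $M$ be the fundamental solutions of the two sides, multiplied on the left by the inverses of their values at $Q=\tilde\tau=0$. Then
\begin{equation}\label{birk}
\Psi^\circ\tM=M\Psi.
\end{equation}
\end{thm}

Iritani's maps preserve parity, which is why we may restrict to even cohomology. At $Q=\tilde\tau=0$, the sections of the right hand side which are flat in $q$ and $z$ are
$$s_Y^\circ(a)=e^{-\tau^\circ/z}z^{-\mu}z^{c_1(Y)}\hG_Y\Ch(a),\qquad s_j^\circ(a)=e^{-\varsigma_j^\circ/z}q^{\rho/kz}z^{-\mu}z^{c_1(Z)}\hG_Z\Ch(a).$$
Those of the left hand side are denoted by $s^\circ_{\tY}(a)$. They involve only the curves contracted by $\varphi$.

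By homogeneity, $\Psi^\circ$ is essentially a series in $zq^{-1/k}$. It solves a linear differential system whose only positive slope is $1$. So it is Gevrey of order one, and Borel summable in all but finitely many directions \cite[Ch.~7]{PS}. Fix a small closed interval $I$ of such directions $\theta$, very close to $-3\pi/4$, and let $\Psi_I^\circ$ be the sum. It intertwines the connections in $q$ and $z$. Like $\Psi^\circ$, it commutes with multiplication by $H^2(Y)$. Thus it induces on flat sections a linear isomorphism
$$\Theta:\Lambda(\tY)_\C\to\Lambda(Y)_\C\oplus\Lambda(Z)_\C^{\oplus k}.$$
The $r$ blocks on the right have growth exponents $0$ and $-k\cos(\theta+(2j+1)\pi/k)$. These are distinct, and we order the blocks by them.

\begin{lem}\label{triangular}
On each summand of \eqref{orlov}, the map $\Theta$ is a nonzero multiple of the identity onto the corresponding block, modulo blocks of smaller growth.
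\end{lem}

\begin{proof}
The computation is that of \cite{ShSh}, keeping track of leading terms. By homogeneity we may put $z=1$ and let $q\to\infty$ with $\arg q=-k\theta$. Since $k\le3$, we have
\begin{equation}\label{args}
|\arg q|<(r+1)\pi/2,\qquad|\arg y_j^{1/k}|<\pi.
\end{equation}

We write $D\cdot f(D)$ for $\jmath_*f(D|_D)$ when $f$ has coefficients in $H(Z)$. Put $\gamma_0=\varphi^*\alpha$ and $\beta_0=\alpha|_Z$, and put $\gamma_1=D\cdot\beta$ and $\beta_1=\beta$. The invariants of contracted curves are those of $\mathcal O(-1)$ on $\p(N_{Z/Y})$. The mirror theorem for this bundle (\cite{Gi}, see \cite[\S\S 3, 4]{ShSh}) and the divisor equation give, for $m=0,1$,
$$M^\circ_{\tY}(q,z)\gamma_m=\gamma_m\,q^{-D/z}\sum_{d\ge0}q^d\frac{\prod_{l=m}^{d+m-1}(D-lz)}{\prod_i\prod_{l=1}^d(\delta_i-D+lz)}.$$
Here the factor $q^{-D/z}$ is included so as to have a solution in the $q$ direction. We also have (see \cite[\S 15.4]{Fu})
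$$\hG_{\tY}=\varphi^*\hG_Y\cdot\Gamma(1+D)\prod_i\frac{\Gamma(1+\delta_i-D)}{\Gamma(1+\delta_i)},\qquad\pi_*f(D)=-\Res_\lambda\frac{f(\lambda)}{\prod_i(\delta_i-\lambda)},$$
and $\Ch(\Phi_ja)=\Ch(a)e^{-2\pi ijD}(1-e^{-2\pi iD})$.

Now $(s^\circ_{\tY}(a),\gamma_m)=\int\hG_{\tY}\Ch(a)\,M^\circ_{\tY}(q,-1)\gamma_m$. After pushing forward, the term of index $d$ becomes a sum of residues near $\lambda=d$. With the reflection formula we obtain
\begin{align}
(s^\circ_{\tY}(\varphi^*a),\gamma_m)&=(1-m)\int_Y\alpha\,\hG_Y\Ch(a)+\int_Z\beta_m\hG_Z\Ch(a)\,G_m(q),\label{pairY}\\
(s^\circ_{\tY}(\Phi_ja),\gamma_m)&=(-1)^m2\pi i\int_Z\beta_m\hG_Z\Ch(a)\,H_m(y_j),\label{pairZ}
\end{align}
where
$$G_m(q)=-\sum\Res q^\lambda\Gamma(\lambda+m)\prod_i\Gamma(\delta_i-\lambda),\qquad H_m(y)=-\sum\Res\frac{y^\lambda\prod_i\Gamma(\delta_i-\lambda)}{\Gamma(1-m-\lambda)}.$$
The sums run over the poles near $0,1,2,\dots$. By \eqref{args}, $G_m$ is a convergent Mellin--Barnes integral along $\operatorname{Re}\lambda=-1/2$, so $G_m=O(|q|^{-1/2})$. The function $H_m$ is the Meijer function $G^{r,0}_{1,r}$. By \eqref{args} and Barnes' formula \cite[\S 5.7]{Lu},
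$$H_m(y_j)=(2\pi)^{(k-1)/2}k^{-1/2}e^{-ky_j^{1/k}}y_j^{(\rho+m-r/2)/k}\bigl(1+O(q^{-1/k})\bigr).$$
Both estimates are uniform for small complex $\delta_i$, so they may be expanded in the Chern roots.

On the other hand, let $\Theta(e)=(a_Y,a_0,\dots,a_{k-1})$. The inverse adjoint of $\Psi^\circ_I$ has asymptotic expansion $\Psi^\circ(q,-1)$. So each nonzero block contributes to $(s^\circ_{\tY}(e),\gamma_m)$ at most its own exponential times a power of $|q|$. By Theorem \ref{iritani}, the contribution of $a_Y$ for $m=0$ is $\int_Y\alpha\,\hG_Y\Ch(a_Y)+o(1)$. The contribution of $a_j$ for $m=1$ is
$$\kappa_j\,e^{-ky_j^{1/k}}q^{(2-r)/2k}\Bigl(\int_Z\beta\,y_j^{\rho/k}\hG_Z\Ch(a_j)+o(1)\Bigr).$$
As $\alpha$ and $\beta$ vary, these formulas detect the nonzero block of $\Theta(e)$ of largest growth, and they determine its value. Comparison with \eqref{pairY} and \eqref{pairZ} proves the lemma.
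\end{proof}

\subsection{Atoms of a blow-up}
Put $q=1$ and $Q^d=x^{\omega\cdot d}$, with $\omega$ ample on $Y$. Let $v$ stand for either system of coordinates $(x,\tilde\tau)$ or $(x,\tau-\tau^\circ,\varsigma_j-\varsigma_j^\circ)$. The class $N\varphi^*\omega+c_1(\tY)$ is ample for large $N$, and $c_1(\tY)\cdot d=O(m)$ for a nonzero invariant with $m\ge3$ insertions. So, as in \S\ref{growth}, $\tY$ is convergent if and only if its quantum product converges near $v=0$.

We use two scales of Banach spaces of matrix series, in the spirit of \cite{CI}:
$$\mathcal G_\sigma=\Bigl\{\sum_{l\ge0}a_lz^l:\sup_l\frac{\|a_l\|\sigma^l}{l!}<\infty\Bigr\},\qquad\mathcal E_\epsilon=\Bigl\{\sum_{l\ge0}a_lz^{-l}:\sup_l\frac{\|a_l\|\,l!}{\epsilon^l}<\infty\Bigr\}.$$
Let $[\ ]_+$ and $[\ ]_-$ denote the parts of degree $\ge0$ and $<0$ in $z$. From $l!\,m!\le(l+m)!\le2^{l+m}l!\,m!$ one gets the following inclusions, for $\epsilon\le\sigma/4$ and for products in either order, with bounds independent of $\epsilon$ and $\sigma$:
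\begin{equation}\label{products}
\mathcal G_\sigma\mathcal G_\sigma\subset\mathcal G_\sigma,\quad\mathcal E_\epsilon\mathcal E_\epsilon\subset\mathcal E_{2\epsilon},\quad[\mathcal G_\sigma\mathcal E_\epsilon]_+\subset\mathcal G_{\sigma/2},\quad[\mathcal G_\sigma\mathcal E_\epsilon]_-\subset\mathcal E_\epsilon.
\end{equation}

\begin{lem}\label{analytic}
Let $Z$ be convergent. Then $Y$ is convergent if and only if $\tY$ is. In this case the change of variables converges near $v=0$. Moreover, for small $v$, the matrix $\Psi_I=M^{-1}\Psi_I^\circ\tM$ has an invertible limit as $z\to0$ with $\arg z\in I$.
\end{lem}

\begin{proof}
Suppose that one side converges. Let $P=\sum P_l(v)z^{-l}$ be its normalized solution, $M$ or $\tM$. If $\partial=\sum v_i\partial/\partial v_i$, the differential equations in $v$ give
$$(z\partial+\operatorname{ad}\omega)P=P\,A(v),$$
where $A$ is holomorphic, independent of $z$, and zero at $v=0$. This is a regular singular system, so $P$ is holomorphic in $v$. Since $\operatorname{ad}\omega$ is nilpotent, the part of $P$ of degree $m$ in $v$ is a polynomial in $z^{-1}$ of degree at most $Nm$, for a fixed $N$. In other words, $P_l$ vanishes to order at least $l/N$ at $v=0$. The equation in $z$ gives $\|P\|\le Ce^{C/|z|}$ uniformly in $v$, hence $\|P_l\|\le C_1^l/l!$. The same statements hold for $P^{-1}$. By the Schwarz lemma, for every $\epsilon>0$,
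\begin{equation}\label{small}
P^{\pm1}\text{ has norm at most $1$ in }\mathcal E_\epsilon\text{ for all sufficiently small }v.
\end{equation}

Write \eqref{birk} as $FP'=P\Psi'$. Here $(F,P',\Psi')$ is $(\Psi^\circ,\tM,\Psi)$ if $P=M$, and $((\Psi^\circ)^{-1},M,\Psi^{-1})$ if $P=\tM$. Choose $\sigma$ with $F^{\pm1}\in\mathcal G_{2\sigma}$. The series $f=FP'$ satisfies $[P^{-1}f]_-=0$ and $[F^{-1}f]_+=1$. With $f_\pm=[f]_\pm$, this reads
$$f_-=-P[P^{-1}f_+]_-=:\mathsf Af_+,\qquad f_+=F-F[F^{-1}f_-]_+=:F+\mathsf Bf_-.$$
These equations have a unique formal solution in $v$, because $\mathsf A=0$ at $v=0$.

By \eqref{products} and \eqref{small}, $\mathsf A$ is uniformly bounded from $\mathcal G_\sigma$ to $[\mathcal E_{2\epsilon}]_-$. The inclusion of the latter space in $\mathcal E_{\sigma/2}$ has norm $O(\epsilon)$, and $\mathsf B:\mathcal E_{\sigma/2}\to\mathcal G_\sigma$ is bounded. So $\mathsf{BA}$ is a contraction for small $v$, and $f_+=\sum_n(\mathsf{BA})^nF$ converges uniformly. It follows that $P'=1+[F^{-1}f_-]_-$ and $\Psi'=[P^{-1}f_+]_+$ have coefficients holomorphic in $v$, and that $\Psi'$ is bounded in $\mathcal G_{\sigma/2}$. The coefficient of $z^{-1}$ in $P'$, applied to the unit, is the change of variables. Its derivatives in the new variables are the quantum multiplications. This proves the assertions about convergence.

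Now \eqref{small} holds for both $M$ and $\tM$. After decreasing $\sigma$, the series $\Psi$ is bounded in $\mathcal G_\sigma$, and $\|\Psi_I^\circ-\Psi^\circ_{\le n}\|\le Cn!(|z|/\sigma)^n$. Here the subscript denotes truncation in $z$. By \eqref{birk},
$$\Psi^\circ_{\le n}\tM-M\Psi_{\le n}=\bigl(M\Psi_{>n}-\Psi^\circ_{>n}\tM\bigr)_{\le n}.$$
The norm of the right hand side is at most
$$C\sum_{l\ge1,\,m\ge0}\frac{(n+l)!}{\sigma^{n+l}}\frac{\epsilon^{l+m}}{(l+m)!}|z|^{n-m}\le C'\,n!\Bigl(\frac{2|z|}\sigma\Bigr)^ne^{\epsilon/|z|}.$$
Take $n=\lfloor\sigma/(4|z|)\rfloor$. Then $\Psi_I-\Psi_{\le n}=O(2^{-n}e^{2\epsilon/|z|})$, which tends to zero if $\epsilon$ is small. With this choice of $n$, $\Psi_{\le n}$ tends to the invertible matrix $\Psi|_{z=0}$.
\end{proof}

\begin{prop}\label{blowup}
Let $Z$ be good. Then $Y$ is good if and only if $\tY$ is, and in this case $\At(\tY)=\At(Y)+k\At(Z)$.
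\end{prop}

\begin{proof}
By Lemma \ref{analytic} we may assume that all three varieties are convergent. Take $v$ small with $x>0$. By the divisor equation, $v$ corresponds to points of $\Omega_{\tY}$, $\Omega_Y$ and $\Omega_Z$, obtained by adding $\omega\log x$. The flat sections there are $\tM^{-1}x^{-\omega/z}s^\circ_{\tY}$ on one side, and $M^{-1}x^{-\omega/z}(s_Y^\circ\oplus\bigoplus s_j^\circ)$ on the other. So $\Psi_I$ induces $\Theta$, and $\Theta$ preserves growth exponents by Lemma \ref{analytic}. The change of variables is a local isomorphism for fixed $x$. We can therefore choose $v$, and then $\theta\in I$, so that all these points are generic.

For small $v$, the exponents of the $r$ blocks lie in disjoint intervals. By Lemma \ref{triangular}, the growth filtration of $\tY$ is obtained by adding the summands of \eqref{orlov} in some order, each refined by the growth filtration of $Y$ or $Z$. Since $\chi$ is block triangular on \eqref{orlov}, this filtration is admissible if and only if all these refinements are. The formula for the atoms follows from $(*)$ and Lemma \ref{mutation}.
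\end{proof}

\begin{cor}\label{birational}
Let $Y,Y'$ be birational smooth projective fourfolds, with $Y$ good. Then $Y'$ is good. Every atom occurring in $\At(Y)-\At(Y')$ has rank at most two or is $\Lambda(S)$ for a surface $S$ with nef canonical class.
\end{cor}

\begin{proof}
Points, curves of positive genus and surfaces with nef canonical class have no quantum corrections. For surfaces this is because the virtual dimension $-K_S\cdot d-1$ is negative. So such a $Z$ is good, with the single atom $\Lambda(Z)$.

Projective spaces are convergent \cite{I1}. At $\tau=0$ their spectrum is simple, and the flat sections with pure exponential asymptotics come from a full exceptional collection \cite[\S 5]{GGI}. So they are good, with atoms of rank one.

Let $C$ be a curve of positive genus. On $\p^1\times C$ only the class of a ruling contributes. The divisor class of a ruling generates a nilpotent ideal of codimension two in the quantum ring, so there are at most two eigenvalues. At $\tau=0$ the connection and the lattice are tensor products of those of $\p^1$ and $C$. So $\p^1\times C$ is good, with atoms of rank two.

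By Proposition \ref{blowup} and the classification of surfaces, every variety of dimension at most two is good, with atoms as in the statement. We conclude by weak factorization \cite{AKMW} and Proposition \ref{blowup}.
\end{proof}

\section{Rationality versus stable rationality}

\begin{thm}\label{converse}
Let $X,X'\subset\p^7$ be smooth complete intersections of three quadrics, and suppose that $X$ contains no surface of odd degree. Then $X$ is not rational. If $X'$ is birational to $X$, their transcendental lattices are Hodge isometric.
\end{thm}

\begin{proof}
Let $X_0$ be general among those containing a plane. By \cite[Example 2.1]{RS}, the blow-up of $X_0$ along the plane is the blow-up of $\p^4$ along a smooth surface $U$ with $K_U$ ample, $K_U^2=2$ and $b_2(U)=44$. By Proposition \ref{blowup}, $X_0$ is good, and its atoms are $\Lambda(U)$ and two of rank one. Gromov--Witten invariants are invariant under deformation. So every $X$ is good, with two atoms of rank one and an atom $A\subset\Lambda(X)$ of rank $46$. As a lattice with a bilinear form, $A$ is isometric to $\Lambda(U)$.

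Let $P\subset H^4(X,\Z)$ be the orthogonal complement of the primitive vector $h^2$. It has rank $43$ and discriminant $\pm8$. View $p\in P$ as an element of $\Lambda(X)_{\mathbb Q}$ through $\ch$. Then
\begin{equation}\label{ctwo}
\chi(a,p)=\chi(p,a)=-c_2(a)\cdot p\qquad\text{for all }a\in\Lambda(X).
\end{equation}
By unimodularity $P\subset\Lambda(X)$. It is saturated, because a class $a$ with $\ch(a)\in P_{\mathbb Q}$ has $\ch(a)=-c_2(a)$. The Hodge structure $\Lambda(X)/A$ has type $(0,0)$, while $P$ has no nonzero Hodge class when $X$ is very general. So $P\subset A$ for very general $X$, and then for all $X$ by deformation.

On a surface $S$ one has
$$\chi(a,a')-\chi(a',a)=K_S\cdot\bigl(\rk(a')c_1(a)-\rk(a)c_1(a')\bigr).$$
If $K_S$ is numerically nonzero, the kernel of this skew form consists of the classes with $\rk=0$ and $K_S\cdot c_1=0$, and on it $\chi(a,a')=-c_1(a)\cdot c_1(a')$. So the radical of $\chi$ on the kernel has rank one exactly when $K_S^2\ne0$. It is then generated by the class of a point.

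Let $A_0\subset A$ be this kernel for $A\simeq\Lambda(U)$, and let $e$ generate its radical. The quotient $A_0/\Z e$ is $K_U^\perp\subset H^2(U,\Z)$ up to sign, of rank $43$ and discriminant $\pm2$. By \eqref{ctwo} we have $P\subset A_0$, and comparing discriminants shows that $P\oplus\Z e$ has index two in $A_0$. Take $a_0\in A_0$ outside it and write
$$2a_0=p+me,\qquad p\in P.$$
Since $\Z e$ and $P$ are saturated, $p\notin2P$ and $m$ is odd. For $p'\in P$, the number $p\cdot p'=2\chi(a_0,p')$ is even. The orthogonal of $P$ in $H^4(X,\Z/2)$ is spanned by $h^2$, so $p\equiv h^2$ modulo $2$. With \eqref{ctwo} this gives
\begin{equation}\label{parity}
\chi(a,e)\equiv c_2(a)\cdot h^2\pmod2\qquad\text{for all }a\in A.
\end{equation}

Suppose that $A$ is Hodge isometric to $\Lambda(S)$ for a surface $S$. Then $\pm e$ corresponds to the class of a point. The class of $\mathcal O_S$ gives a Hodge class $a\in A$ with $\chi(a,e)=\pm1$. By \eqref{parity}, $c_2(a)$ is an integral Hodge class of odd degree. It is algebraic by \S\ref{attached}, against our hypothesis.

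By Corollary \ref{birational}, $A$ is therefore an atom of every smooth projective fourfold birational to $X$. It is not an atom of $\p^4$, so $X$ is not rational. If $X'$ is birational to $X$, then $A$ is Hodge isometric to the atom of rank $46$ of $X'$. The transcendental lattice is recovered as the smallest saturated Hodge substructure of $A$ with quotient of type $(0,0)$.
\end{proof}

\begin{thm}\label{main}
There exist smooth complete intersections of three quadrics in $\p^7$ which are stably rational and not rational. More precisely, there are infinitely many irreducible hypersurfaces $\cD\subset\tB$, whose union is analytically dense and whose images in $\cM$ have dimension nine, such that:
\begin{enumerate}
\item $X_b\times\p^{11}$ is rational for every $b\in\cD$;
\item for very general $b\in\cD$, the fourfold $X_b$ contains no surface of odd degree, is not rational, and is birational to at most countably many members of $\cM$;
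\item the conclusions of $(2)$ also hold for some $X_b$, $b\in\cD$, defined over a number field.
\end{enumerate}
\end{thm}

\begin{proof}
Take the hypersurfaces of Proposition \ref{dense}. Part (1) is Theorem \ref{stable}.

Let $b\in\cD$ lie over $\cB^\circ$ and satisfy $\rho(J_b)=\rho_0$, as a very general point does. By Proposition \ref{descent} and Lemma \ref{picard}, the form $q_{X_b}$ is anisotropic. By \S\ref{attached}, $X_b$ contains no surface of odd degree. So it is not rational by Theorem \ref{converse}. By the same theorem, every member of $\cM$ birational to $X_b$ has the same transcendental lattice. This lattice has countably many embeddings in $H^4(X_b,\Z)$, and each of them determines a period point. The infinitesimal Torelli theorem \cite{Fl} then leaves countably many members of $\cM$. This proves (2).

The hypersurfaces of $\tB$ along which $\rho(\Sigma_b)$ jumps form a countable set which is stable under $\operatorname{Aut}(\C)$. Hence $\cD$ is defined over $\overline{\mathbb Q}$. A smooth proper family over a $\overline{\mathbb Q}$-variety has a closed fiber with the same Picard number as the geometric generic fiber, by a theorem of Andr\'e (see \cite[Theorem 1.1]{MP}). So there is a point $b\in\cD(\overline{\mathbb Q})$ over $\cB^\circ$ with $\rho(J_b)=\rho_0$, and (3) follows.
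\end{proof}

\end{document}
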